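\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\Y}{\mathrm{Y}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

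\title{Instability of radially anisotropic spherical galaxies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the radial orbit instability for the three-dimensional gravitational Vlasov--Poisson system. We consider compactly supported spherical steady states that decrease in the energy and in the angular momentum $L$ of the stars. A mild singularity at $L=0$, however weak, produces infinitely many growing modes. This covers the polytropes with anisotropy $0<\beta<1/2$, as predicted by Palmer and Papaloizou in 1987. We then show that the growing modes destroy spherical symmetry in the nonlinear evolution. Finally, every compactly supported decreasing isotropic model is an $L^p$ limit, $p<\infty$, of nonlinearly unstable steady states that are as smooth as its profile and still decrease in the energy. Hence the stability theorem for decreasing isotropic models does not extend to anisotropic ones, even smooth ones with arbitrarily small global anisotropy.
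\end{abstract}

\maketitle

\section{Introduction}

A galaxy, regarded as a collisionless gas of stars, has a phase space density $f(t,x,v)\ge0$ that solves the Vlasov--Poisson system
\begin{equation}\label{VP}
\begin{cases}
\partial_tf+v\cdot\nabla_xf-\nabla\phi_f\cdot\nabla_vf=0,\qquad z=(x,v)\in\RR^3\times\RR^3,\\
\phi_f=-|x|^{-1}*\rho_f,\qquad \rho_f=\int f\,dv.
\end{cases}
\end{equation}
This paper concerns the stability of its spherical steady states
\begin{equation}\label{steady}
f_0=F(E,L),\qquad E=\tfrac12|v|^2+U(r),\qquad L=|x\times v|,
\end{equation}
where $r=|x|$ and $U=\phi_{f_0}$. The state is \emph{isotropic} if $F$ does not depend on $L$.

Completing a line of work begun by Antonov, Lemou, M\'ehats and Rapha\"el proved that continuous, compactly supported states with $F_E<0$ are nonlinearly stable under spherical perturbations \cite{LMR11}, and that the isotropic ones are orbitally stable under all perturbations \cite{LMR12}. This leaves the case of anisotropic states under nonspherical perturbations. Since the 1970s it has been expected that an excess of nearly radial orbits deforms a spherical galaxy into a bar \cite{Ant73,PS81}. This \emph{radial orbit instability} is supported by formal calculations and by many simulations \cite{BT,MP}. To our knowledge, however, there has been no mathematical proof that any state \eqref{steady} with $F_E<0$ is unstable. We give one in the following class.

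\begin{definition}\label{def:adm}
A nonzero steady state \eqref{steady} of finite mass is \emph{admissible} if:
\begin{enumerate}[label=\roman*)]
\item $F$ is continuous on $\RR\times(0,\infty)$ and there is $E_0<0$ such that $F=0$ for $E\ge E_0$, while for $E<E_0$ the function $F$ is $C^1$ with $F_E<0$ and $F_L\le0$;
\item $\rho_0:=\rho_{f_0}$ is continuous on $\RR^3\setminus\{0\}$ and, for some $s\in[0,1)$,
\begin{equation}\label{adm}
\int\big(f_0+|F_E|+|x|\,|F_L|\big)\,dv\le C|x|^{-s}.
\end{equation}
\end{enumerate}
\end{definition}

The main examples (see Lemma \ref{lem:examples}) are the compactly supported steady states with
\begin{equation}\label{family}
F(E,L)=G(E_0-E)\,(b^2+L^2)^{-\beta},\qquad b\ge0,\quad 0\le\beta<\tfrac12,
\end{equation}
where $G\in C(\RR)$ vanishes on $(-\infty,0]$ and is $C^1$ with $G'>0$ on $(0,\infty)$. They include the King models and the polytropes
\begin{equation}\label{poly}
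F=(E_0-E)_+^k\,L^{-2\beta},\qquad 0<k<\tfrac72-3\beta,
\end{equation}
whose support is compact by \cite{BFH}.

Setting $f=f_0+g$ in \eqref{VP} and dropping the quadratic term gives $\partial_tg=\cL g$, where
\begin{equation}\label{cL}
\cL:=-\cD+\cK,\qquad \cD:=v\cdot\nabla_x-\nabla U\cdot\nabla_v,\qquad \cK g:=\nabla\phi_g\cdot\nabla_vf_0 .
\end{equation}
We consider $\cL$ on $L^1(\RR^6)$. Let $\X$ be the real space $\dot H^1(\RR^3)\subset L^6$, with $\langle\phi,\psi\rangle_\X=\frac1{4\pi}\int\nabla\phi\cdot\nabla\psi$. Let $\X_\ell\subset\X$ consist of the functions $h(r)P_\ell(x_3/r)$, where $P_\ell$ is the Legendre polynomial. A \emph{growing mode of degree $\ell$} is a real eigenfunction $g$ of $\cL$ with a positive eigenvalue and with $\phi_g\in\X_\ell$.

\begin{theorem}\label{thm:lin}
Let $f_0$ be admissible and set
\[
\Sigma:=\big\{E\in(U(0),E_0):\ F(E,L)\to\infty\text{ as }L\to0\big\}.
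\]
If $\Sigma$ has positive measure, then $\cL$ has an infinite sequence of growing modes of degree $2$, with eigenvalues $\lambda_j\downarrow0$. If $\Sigma\cap(E_1,E_0)$ has positive measure for every $E_1<E_0$, the same holds in every even degree $\ell\ge2$.
\end{theorem}

In particular all polytropes \eqref{poly} with $0<\beta<\frac12$ are unstable, whereas those with $\beta=0$ are stable. We do not treat $\beta\ge\frac12$. There $\nabla_vf_0$ is not locally integrable, and \eqref{cL} no longer acts on $L^1$.

The instability persists for the full system. We call $f$ \emph{even} if $f(-z)=f(z)$. Recall that every nonnegative datum in $C^1_c(\RR^6)$ launches a unique global classical solution of \eqref{VP}, with compact support on bounded time intervals \cite{Pf,Sch}.

\begin{theorem}\label{thm:nonlin}
Let $f_0$ be admissible, with a growing mode of even degree. There are an even function $g_\sharp\in C_c^\infty(\{E<E_0,\,L>0\})$ and constants $\sigma,\delta_0,\eps_0,C_0>0$ with the following property. Let $0<\delta<\delta_0$, and let $f_{\rm in}\in C^1_c(\RR^6)$ be even and nonnegative with
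\[
\|f_{\rm in}-f_0-\delta g_\sharp\|_{L^1}\le\sigma\delta .
\]
Then at some time $0\le t\le C_0|\log\delta|$ the solution of \eqref{VP} with datum $f_{\rm in}$ satisfies
\begin{equation}\label{break}
\|\rho_{f(t)}-\tilde\rho(\cdot-a)\|_{L^1(\RR^3)}\ge\eps_0\qquad\text{for every radial }\tilde\rho\in L^1(\RR^3)\text{ and every }a\in\RR^3 .
\end{equation}
\end{theorem}

For small $\delta$ one may take $f_{\rm in}=f_0+\delta g_\sharp$ if $f_0\in C^1$, and a mollification of it otherwise. Conclusion \eqref{break} is stronger than orbital instability: the spatial density moves a fixed distance away from all spherical densities, whatever their centre.

Our last result shows that unstable states need be neither singular nor strongly anisotropic.

\begin{theorem}\label{thm:smooth}
Let $f_*=G(E_0-E)$ be an admissible isotropic state, and let $1\le p<\infty$, $\eta>0$ and $N\ge1$. There is an admissible state $f_0$ of the form \eqref{family}, with the same $G$ and with $b,\beta>0$, such that:
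\begin{enumerate}[label=\arabic*)]
\item $\|f_0-f_*\|_{L^p}<\eta$, and $f_0$ is supported in a ball that depends only on $f_*$;
\item if $G\in C^k(\RR)$ with $0\le k\le\infty$, then $f_0\in C_c^k(\RR^6)$;
\item $f_0$ has $N$ independent growing modes of degree $2$, so Theorem \ref{thm:nonlin} applies to it.
\end{enumerate}
\end{theorem}

Thus there are nonlinearly unstable spherical steady states in $C_c^\infty$ with $F_E<0$ (Remark \ref{rem:Cinfty}). A common rule of thumb places the onset of instability at $2K_r/K_t\approx1.7$, where $K_r$ and $K_t$ are the radial and tangential kinetic energies \cite{PS81,FP}. This ratio is $1$ for isotropic states. By Theorem \ref{thm:smooth}, no threshold larger than $1$ guarantees stability.

\subsection{An instability criterion for spherical steady states}
Our starting point is the method by which Cao-Labora, Colombo, Dolce and Ventura \cite{CCDV} found the unstable spectrum of the Taylor--Green vortex. They split the energy of a Hamiltonian operator into a coercive part, which gives a skew-adjoint generator, and a part of finite rank. They then compress the resolvent of that generator to the range of the second part. Unstable eigenvalues are the points where the resulting matrix is singular. On the positive real axis the matrix tends to the identity at infinity, and its behaviour at zero is read from the spectral measure of the generator.

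Here the skew-adjoint generator is $\cD$. The remaining part is self-gravity, which acts only through the potential. For $\lambda>0$ we therefore define an operator $\cM_\lambda$ on potentials by
\begin{equation}\label{defM}
\langle\cM_\lambda\phi,\psi\rangle_\X:=\langle\phi,\psi\rangle_\X+\int(\cG_\lambda\phi)\,\psi\,dz,\qquad
\cG_\lambda\phi:=(\lambda+\cD)^{-1}(\nabla\phi\cdot\nabla_vf_0).
\end{equation}

\begin{theorem}\label{thm:crit}
Let $f_0$ be admissible. For $\lambda>0$ the operator $\cM_\lambda-\Id$ is compact and self-adjoint on $\X$, and $\cG_\lambda$ maps $\Ker\cM_\lambda$ injectively into $\Ker(\cL-\lambda)$. If $\cM_{\lambda_0}$ is negative definite on an $N$-dimensional subspace of $\X_\ell$, then $\cL$ has $N$ independent growing modes of degree $\ell$ with eigenvalues larger than $\lambda_0$.
\end{theorem}

\subsection{Application of the criterion to nearly radial orbits}
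Each star moves in a plane. We expand $\phi$ along its orbit in time frequencies $\omega$ and in angular frequencies $m$ within that plane. Each harmonic enters $\langle\cM_\lambda\phi,\phi\rangle_\X$ with the weight
\[
F_E\,\frac{\omega^2}{\lambda^2+\omega^2}+F_L\,\frac{m\omega}{\lambda^2+\omega^2}.
\]
The first quotient is the one that appears in \cite[Section 2.3]{CCDV}. It is bounded and monotone in $\lambda$. The second has no sign and is unbounded as $\lambda\to0$.

For even $m$ the frequencies are $\omega=n\Omega+m\varpi$, where $\Omega$ is the radial frequency and $\varpi$ is the rate at which the orbit precesses. We choose test potentials for which the frequencies with $n\ne0$ stay away from zero. In degree $2$ it suffices that $\phi$ vanish near the centre. In higher degrees we support $\phi$ near the edge of the galaxy, which only nearly radial orbits reach. We also prove that $0<\varpi\le CL$. The terms with $n=0$ are then negative, and as $\lambda\to0$ their size is at least a multiple of $\int|F_L|\,dL$. This integral is infinite for $E\in\Sigma$.

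For Theorem \ref{thm:nonlin} we cannot use high Sobolev norms, because $f_0$ may be unbounded and $\nabla U$ need not be Lipschitz. We use the splitting \eqref{cL} once more. The perturbed transport is close to the steady one only in the strong operator topology, but after composition with the compact operator $\cK$ it is close in norm.

\subsection{Related literature}
Linear stability of decreasing models goes back to Antonov and to \cite{DFB,KS}. Nonlinear stability was proved in increasing generality in \cite{GR,GL,LMR11,LMR12}, among other works; see the survey \cite{Mou}. In particular, \cite{GR} shows that many of the polytropes \eqref{poly} are stable under spherical perturbations. On the side of instability, Guo and Lin \cite{GL} proved a criterion by a continuation argument in $\lambda$ for an operator on potentials, of the kind we use for Theorem \ref{thm:crit}. Linearly unstable examples were then constructed in \cite{WGLZ}. They are not monotone in $E$.

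The radial orbit instability was proposed by Antonov \cite{Ant73} for purely radial motions, and found numerically in \cite{PS81,MA,BGH}. It remains under study in astrophysics \cite{Bin26,DV26}. Its explanation by the alignment of slowly precessing orbits adapts an idea of Lynden-Bell \cite{LB}. The closest work to Theorem \ref{thm:lin} is that of Palmer and Papaloizou \cite{PP}. From an approximate equation for slowly growing modes they predicted that distribution functions unbounded at $L=0$ have infinitely many such modes. The divergence that we exploit is the one they identified. Their prediction conflicted with numerical thresholds at positive $\beta$, a conflict attributed in \cite{PPS} to exponentially small growth rates. Smoothed polytropes were studied numerically in \cite{PS15}. The symmetry of the response operator for real $\lambda$, and its use as a test for instability, are due to Goodman \cite{Good}; Theorem \ref{thm:crit} is a rigorous form of that test. None of these works proves nonlinear instability.

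For plasmas, the passage from linear to nonlinear instability was carried out in \cite{GS,Lin05}. We take from Lin \cite{Lin04,Lin05} the idea of working along the perturbed characteristics to avoid a loss of derivatives.

\section{Reduction of the linearized operator}

From now on $f_0$ is admissible, and $\|\cdot\|$ is the norm of $L^1(\RR^6)$ or the corresponding operator norm. We set $F_E=F_L=0$ for $E\ge E_0$.

\subsection{Transport and self-gravity}
By Definition \ref{def:adm}, $U$ belongs to $C^1(\RR^3)\cap C^2(\RR^3\setminus\{0\})$, has bounded gradient, and increases strictly to $0$. Let $R$ be defined by $U(R)=E_0$. Then $\{E<E_0\}$ is a bounded set that projects onto $B_R$. With $v_\perp$ the tangential velocity,
\[
\rho_0(r)=\int F\big(\tfrac12|v|^2+U(r),\,r|v_\perp|\big)\,dv ,
\]
so $\rho_0$ decreases strictly on $(0,R]$. Since $U'(r)/r$ is $4\pi/3$ times the mean of $\rho_0$ over $B_r$,
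\begin{equation}\label{mean}
U'(r)/r\ \text{ is strictly decreasing},\qquad 0<c\le U'(r)/r\le Cr^{-s}\quad\text{on }(0,R].
\end{equation}

On the open set $\mathscr U:=\{L>0\}$, which has full measure, orbits avoid $x=0$. Hence $\cD$ generates a global $C^1$ flow $Z_t$ on $\mathscr U$. Let $\mathbf n:=x\times v/L$, and let $\Gamma_\alpha$ rotate $x$ and $v$ by the angle $\alpha$ about $\mathbf n$. The flows $Z_t$ and $\Gamma_\alpha$ are the Hamiltonian flows of $E$ and $L$. They commute, and they preserve $dz$, $E$, $L$ and $\mathbf n$. We write $\cR$ for the derivative along $\Gamma_\alpha$. The maps $S_tg:=g\circ Z_{-t}$ form a strongly continuous group of isometries of $L^1$. Its generator is $-\cD$, and $(\lambda+\cD)^{-1}=\int_0^\infty e^{-\lambda t}S_t\,dt$ for $\re\lambda>0$.

We have $\nabla_vf_0=F_E\,v+F_L\,\mathbf n\times x\in L^1$. This holds in the sense of distributions, because almost every line parallel to a coordinate axis in $v$ misses $\{L=0\}$, and $f_0$ is absolutely continuous on almost every such line. For $\phi=\phi(x)$ we obtain
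\begin{equation}\label{source}
\nabla\phi\cdot\nabla_vf_0=F_E\,\cD\phi+F_L\,\cR\phi,\qquad
\|\nabla\phi\cdot\nabla_vf_0\|\le C\int_{B_R}|x|^{-s}|\nabla\phi|\,dx .
\end{equation}

\begin{lemma}\label{lem:examples}
A nonzero steady state of the form \eqref{family}, with $E_0<0$ and a continuous potential vanishing at infinity, is admissible with $s=2\beta$.
\end{lemma}

\begin{proof}
The function $B(L)=(b^2+L^2)^{-\beta}$ satisfies $B\le L^{-s}$ and $0\le-B'\le sL^{-1-s}$. Write $L=ru\sin\chi$ with $u=|v|$, which is bounded on the support, and let $W=E_0-U(r)$. Then $dv=2\pi u^2\sin\chi\,du\,d\chi$. The bounds on $f_0$ and $F_L$ in \eqref{adm} follow from $\int_0^\pi(\sin\chi)^{-s}d\chi<\infty$. Moreover
\begin{equation}\label{Gprime}
\int G'(W-\tfrac12u^2)\,L^{-s}\,dv\le Cr^{-s}\int_0^\infty G'(W-\tfrac12u^2)\,u\,du=Cr^{-s}G(W).
\end{equation}
Continuity of $\rho_0$ follows from dominated convergence.
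\end{proof}

\begin{lemma}\label{lem:compact}
The operator $\cK$ is compact on $L^1(\RR^6)$.
\end{lemma}

\begin{proof}
We have $\cK g=\int\rho_g(x')\,k_{x'}\,dx'$, where $k_{x'}:=|x-x'|^{-3}(x-x')\cdot\nabla_vf_0$. Choose $q>3$ with $sq<3$. Since $q'<3/2$, the map $x'\mapsto|\cdot-x'|^{-3}(\cdot-x')$ is continuous into $L^{q'}(B_R)$ and vanishes at infinity. By \eqref{adm} and H\"older's inequality the same is true of $x'\mapsto k_{x'}\in L^1(\RR^6)$. The range of this map is thus relatively compact. Its closed absolutely convex hull is compact and contains the image of the unit ball under $\cK$.
\end{proof}

We use the following standard facts on compact perturbations of the generator of a bounded semigroup \cite[Sections IV.2 and V.3]{EN}. For every $\gamma>0$, the spectrum of $\cL$ in $\{\re\lambda\ge\gamma\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. Suppose none has real part $\gamma$. Let $\Pi_u$ be their spectral projection and $\Pi_s:=\Id-\Pi_u$. Then for some $\gamma'>0$,
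\begin{equation}\label{dich}
\|e^{t\cL}\Pi_s\|\le Ce^{(\gamma-\gamma')t},\qquad\|e^{-t\cL}\Pi_u\|\le Ce^{-(\gamma+\gamma')t},\qquad t\ge0 .
\end{equation}

\subsection{Proof of the instability criterion}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
\textbf{Step 1. Compactness.} Let $\mu:=|F_E|+|F_L|$ and $\Y:=L^2(\mu\,dz)$. The group $S_t$ is unitary and strongly continuous on $\Y$. By \eqref{adm}, $\int\mu\,dv\le C|x|^{-1-s}\mathbf 1_{B_R}$, and this function lies in $L^q$ for some $q>3/2$. So $\mu\in L^1$, and the inclusion $\X\to\Y$ is compact by H\"older's inequality and Rellich's theorem. Since $|\cR\phi|\le|x||\nabla\phi|$, the map $\cR:\X\to\Y$ is bounded. By \eqref{source},
\begin{equation}\label{Gformula}
\cG_\lambda\phi=F_E\big(\phi-\lambda(\lambda+\cD)^{-1}\phi\big)+F_L\,(\lambda+\cD)^{-1}\cR\phi .
\end{equation}
This is clear for $\phi\in C_c^\infty$, and it extends to $\X$ because both sides are continuous from $\X$ to $L^1$. Therefore
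\[
|\langle(\cM_\lambda-\Id)\phi,\psi\rangle_\X|\le\Big(\|\phi-\lambda(\lambda+\cD)^{-1}\phi\|_\Y+C\lambda^{-1}\|\phi\|_\X\Big)\|\psi\|_\Y ,
\]
and $\cM_\lambda-\Id$ is compact. It is norm continuous in $\lambda$, as the resolvent is. When $\lambda\to\infty$ we have $\lambda(\lambda+\cD)^{-1}\to\Id$ strongly on $\Y$, hence uniformly on the unit ball of $\X$. Thus $\cM_\lambda\to\Id$ in norm.

\textbf{Step 2. Symmetry.} The reflection $v\mapsto-v$ preserves $E$ and $L$ and conjugates $S_t$ to $S_{-t}$. For $\phi,\psi\in C_c^\infty(\RR^3)$, it fixes $\phi$ and $\psi$ and changes the sign of $\cR\psi$. Using also the invariance of the weights under $Z_t$ and $\Gamma_\alpha$, we get
\begin{align*}
\int F_E\,(S_t\phi)\,\psi&=\int F_E\,\phi\,S_{-t}\psi=\int F_E\,\phi\,S_t\psi,\\
\int F_L\,(S_t\cR\phi)\,\psi&=-\int F_L\,\phi\,S_{-t}\cR\psi=\int F_L\,\phi\,S_t\cR\psi .
\end{align*}
By \eqref{Gformula}, $\cM_\lambda$ is self-adjoint. It commutes with rotations of $\RR^3$, so it preserves the degree of spherical harmonics and axial symmetry. Hence it preserves $\X_\ell$.

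\textbf{Step 3. The kernel.} Let $\cM_\lambda\phi=0$ and $g:=\cG_\lambda\phi$. By \eqref{defM}, $\Delta\phi=4\pi\rho_g$. The function $\phi-\phi_g$ is then harmonic, and it is in $L^6$ outside a ball because $\rho_g$ has compact support. So $\phi=\phi_g$. This gives $(\lambda+\cD)g=\cK g$, and $g\neq0$ if $\phi\ne0$.

\textbf{Step 4. Counting.} Let $\nu_1(\lambda)\le\nu_2(\lambda)\le\dots$ be the min-max values of $\cM_\lambda$ on $\X_\ell$. Those below $1$ are eigenvalues, repeated according to multiplicity. By Step 1 they are continuous and tend to $1$ as $\lambda\to\infty$. By hypothesis $\nu_N(\lambda_0)<0$, so each of $\nu_1,\dots,\nu_N$ vanishes somewhere in $(\lambda_0,\infty)$. Hence $\sum_{\lambda>\lambda_0}\dim(\X_\ell\cap\Ker\cM_\lambda)\ge N$, and Step 3 concludes the proof.
\end{proof}

\section{The stable subspace of radial perturbations}

We first describe the orbits of the steady flow. We then show that no unstable eigenfunction has a radial density, a fact needed for \eqref{break}.

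\subsection{Orbits and averages}
Consider an orbit in $\mathscr U$ with $E<E_0$. The variable $y=r^2$ satisfies $\dot y^2=Q(y)$ and $\ddot y=\frac12Q'(y)$, where
\begin{equation}\label{Q}
Q(y):=8y\big(E-U(\sqrt y)\big)-4L^2,\qquad Q''=-2\kappa^2,\qquad \kappa^2:=4\pi\rho_0+U'/r .
\end{equation}
Circular orbits fill a null set, and we discard them. For the others, the strictly concave function $Q$ has two simple roots $y_\pm=r_\pm^2$, with $0<r_-<r_+<R$. The radius oscillates between the pericentre $r_-$ and the apocentre $r_+$ with a period $T=T(E,L)$. The polar angle $\theta$ in the orbital plane obeys $\dot\theta=L/r^2$. We write its increment over one period as $\pi+\vartheta(E,L)$, and we set
\[
\Omega:=2\pi/T,\qquad\varpi:=\vartheta/T .
\]
For a function $A$ on phase space let
\[
\langle A\rangle(z):=\frac1{2\pi T}\int_0^T\!\!\int_0^{2\pi}A(\Gamma_\alpha Z_tz)\,d\alpha\,dt .
\]
Since $Z_Tz=\Gamma_{\pi+\vartheta}z$, the inner integral is $T$-periodic in $t$. Both flows preserve the finite measures $|F_E|\,dz$ and $|F_L|\,dz$, so the ergodic theorem gives
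\begin{equation}\label{avg}
\int wA\,dz=\int w\langle A\rangle\,dz\qquad\text{if }w\in\{F_E,F_L\}\text{ and }wA\in L^1 .
\end{equation}
Finally, on rotation invariant functions $dz$ reduces to $8\pi^2L\,dL\,dr\,dv_r$, where $v_r=\dot r$. By rotation invariance, the image of $dz$ under $z\mapsto(E,L,\mathbf n)$ is therefore
\begin{equation}\label{measure}
2\pi L\,T(E,L)\,dE\,dL\,d\mathbf n .
\end{equation}

\subsection{Stability of radial perturbations}
The next result is classical for regular states \cite{DFB,KS}. We include a proof that covers our setting.

\begin{proposition}\label{prop:radial}
Let $g\in L^1$ solve $\cL g=\lambda g$ with $\re\lambda>0$. If $\rho_g$ is radial, then $g=0$.
\end{proposition}

\begin{proof}
The potential $\phi=\phi_g$ is radial and $C^1$ off the origin, and $|\phi|\le\|g\|/r$. So $\cR\phi=0$, and $\phi\in L^2(|F_E|\,dz)$ by \eqref{adm}. Integrating by parts along orbits in $g=(\lambda+\cD)^{-1}\cK g$, we find
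\[
g=F_E\,u,\qquad u:=\phi-\lambda(\lambda+\cD)^{-1}\phi\in L^2(|F_E|\,dz).
\]
By the Cauchy--Schwarz inequality $|x|^{s/2}\rho_g\in L^2$. As $\rho_g$ is supported in $\overline{B_R}$, it belongs to $L^{6/5}$. Thus $\nabla\phi\in L^2$ and $\frac1{4\pi}\int|\nabla\phi|^2=-\int g\bar\phi$.

Measuring time from a pericentre, we expand $\phi(r(t))=\sum_n\phi_ne^{in\Omega t}$, with $\phi_{-n}=\phi_n$. By \eqref{avg},
\begin{equation}\label{radid}
\frac1{4\pi}\int|\nabla\phi|^2\,dx=\int|F_E|\sum_{n\ne0}\frac{n^2\Omega^2}{\lambda^2+n^2\Omega^2}\,|\phi_n|^2\,dz .
\end{equation}
If $\lambda$ is not real, all the quotients have imaginary parts of the same strict sign. Then all terms vanish, and $\phi=0$.

If $\lambda>0$, the sum is at most $\langle|\phi-\phi_0|^2\rangle$. By \eqref{Q}, $\dot y$ is a positive solution of $\ddot\xi+\kappa^2\xi=0$ on $(0,T/2)$. Hence $\int\kappa^2|\xi|^2\le\int|\dot\xi|^2$ for all $\xi\in H_0^1(0,T/2)$. Take $\xi(t)=\int_0^t(\phi-\phi_0)$. Then
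\[
\int|\dot\xi|^2=-\int\bar\xi\,\dot\phi\le\Big(\int|\dot\xi|^2\Big)^{1/2}\Big(\int\kappa^{-2}|\dot\phi|^2\Big)^{1/2},
\]
that is, $\langle|\phi-\phi_0|^2\rangle\le\langle\kappa^{-2}v_r^2|\nabla\phi|^2\rangle$. An integration by parts in $v_r$ gives $\int|F_E|v_r^2\,dv=\rho_0$. So \eqref{radid} and \eqref{avg} yield
\[
\int|\nabla\phi|^2\le\int\frac{4\pi\rho_0}{\kappa^2}|\nabla\phi|^2 .
\]
Since $4\pi\rho_0<\kappa^2$, again $\phi=0$. In both cases $g=F_Eu=0$.
\end{proof}

\section{Proof of instability}

For $r_0\in(0,R)$, let $\cO(r_0)$ be the union of the noncircular orbits in $\mathscr U$ with $E<E_0$ and $r_+>r_0$. Theorem \ref{thm:lin} will follow from the criterion and the next statement.

\begin{proposition}\label{prop:neg}
Let $\ell\ge2$ be even. Suppose that $\Sigma\cap(U(r_0),E_0)$ has positive measure and that
\begin{equation}\label{nonres}
\ell\sup_{\cO(r_0)}\vartheta<2\pi .
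\end{equation}
Then for every $N$ there are an $N$-dimensional space $V\subset\X_\ell\cap C_c^\infty(\RR^3)$ and $\lambda>0$ such that $\cM_\lambda$ is negative definite on $V$.
\end{proposition}

\subsection{Precession of the orbits}
The inequalities $0<\vartheta<\pi$ are well known \cite[Chapter 3]{BT}. We need a quantitative form that allows a density cusp at the centre.

\begin{lemma}\label{lem:prec}
For each $r_0\in(0,R)$ there are $c,C>0$ such that, on $\cO(r_0)$,
\[
c\le T\le C,\qquad 0<\vartheta\le CL,\qquad\vartheta\le\pi-c .
\]
Moreover $\sup_{\cO(r_0)}\vartheta\to0$ as $r_0\to R$.
\end{lemma}

\begin{proof}
\textbf{Step 1. Comparison with a harmonic potential.} Let $u(y):=U(\sqrt y)$, and write $u[y_1,y_2]$ for its difference quotients. By \eqref{mean}, $u$ is increasing and strictly concave, and $u[y_1,y]\le u[0,y]\le Cy^{-s/2}$ for $0\le y_1<y\le R^2$. Put $D(y):=(y-y_-)(y_+-y)$, and let $\tilde u$ be the affine function that agrees with $u$ at $y_\pm$. On $(y_-,y_+)$,
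\[
u=\tilde u+Dd,\qquad d(y):=\frac{u[y_-,y]-u[y,y_+]}{y_+-y_-}>0 .
\]
The quadratic polynomial $8y(E-\tilde u)-4L^2$ vanishes at $y_\pm$. It therefore equals $4A_0D$, with $A_0:=2u[y_-,y_+]\le C$. Evaluating it at $y=0$, and comparing it with $Q$, we get
\[
L^2=A_0\,y_-y_+,\qquad Q=4AD,\qquad A(y):=A_0-2y\,d(y)<A_0 .
\]
By the error formula for linear interpolation, $4A(y)$ is a value of $-Q''/2=\kappa^2$ on $[y_-,y_+]$. So $A\ge c$ by \eqref{mean}. Now
\[
T=\int_{y_-}^{y_+}\frac{dy}{\sqrt{AD}},\qquad
\pi+\vartheta=\int_{y_-}^{y_+}\frac{L\,dy}{y\sqrt{AD}},\qquad
\int_{y_-}^{y_+}\frac{dy}{\sqrt D}=\int_{y_-}^{y_+}\frac{\sqrt{y_-y_+}\,dy}{y\sqrt D}=\pi .
\]
Hence $c\le T\le C$, and
\begin{equation}\label{theta}
0<\vartheta=L\int_{y_-}^{y_+}\frac{A^{-1/2}-A_0^{-1/2}}{y\sqrt D}\,dy\le CL\int_{y_-}^{y_+}\frac{d(y)}{\sqrt D}\,dy .
\end{equation}

\textbf{Step 2. Small angular momentum.} We have $y_-=L^2/(A_0y_+)\le CL^2$. So for $L\le L_0$, with $L_0$ small, $y_+-y_-\ge r_0^2/2$ and $d(y)\le Cy^{-s/2}\le C(y-y_-)^{-s/2}$. As $s<1$, the last integral in \eqref{theta} is bounded. Thus $\vartheta\le CL$, and after decreasing $L_0$ also $\vartheta\le\pi/2$.

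\textbf{Step 3. The other orbits.} If $L\ge L_0$, then $r_-\ge c$ and $U(r_+)\le E_0-L_0^2/(2R^2)$. Hence $4\pi\rho_0r^4/L^2\ge c$ along the orbit. Differentiating Binet's equation $(1/r)_{\theta\theta}+1/r=r^2U'/L^2$ shows that $\xi=(1/r)_\theta$ solves
\[
\xi_{\theta\theta}+\big(1+4\pi\rho_0r^4/L^2\big)\xi=0 .
\]
Consecutive zeros of $\xi$ are $(\pi+\vartheta)/2$ apart. By Sturm's comparison theorem, $\pi+\vartheta\le2\pi/\sqrt{1+c}$. This gives both upper bounds on $\vartheta$ for $L\ge L_0$.

Finally, on $\cO(r_0)$ we have $L^2=2r_+^2(E-U(r_+))\le2R^2(E_0-U(r_0))$. The last claim follows from the bound $\vartheta\le CL$ on $\cO(R/2)$.
\end{proof}

\subsection{Negative directions of \texorpdfstring{$\cM_\lambda$}{M}}

\begin{proof}[Proof of Proposition \ref{prop:neg}]
\textbf{Step 1. An upper bound for the quadratic form.} Let $\phi=h(r)P_\ell(x_3/r)$, with $h$ real, smooth and supported in $[r_0,R]$. The operator $\lambda(\lambda+\cD)^{-1}$ is a contraction of $L^2(|F_E|\,dz)$, and $F_E\le0$. So the first term of \eqref{Gformula} contributes a nonpositive amount, and by \eqref{avg}
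\begin{equation}\label{form1}
\langle\cM_\lambda\phi,\phi\rangle_\X\le\|\phi\|_\X^2-\int_{\cO(r_0)}|F_L|\,\big\langle\phi\,(\lambda+\cD)^{-1}\cR\phi\big\rangle\,dz .
\end{equation}
Fix an orbit in $\cO(r_0)$, and measure $t$ and $\theta$ from a pericentre $z$. The projection of $(0,0,1)$ on the orbital plane has length $\varsigma=(1-\mathbf n_3^2)^{1/2}$. Since $P_\ell$ is an even polynomial of degree $\ell$,
\[
P_\ell(\varsigma\cos\alpha)=\sum_{|m|\le\ell,\ m\text{ even}}a_m(\varsigma)\,e^{im\alpha},
\]
where the $a_m$ are real and bounded, and $a_\ell$ is a nonzero multiple of $\varsigma^\ell$. The angle $\theta(t)-\varpi t$ increases by $\pi$ in one period. For even $m$ we can therefore expand
\[
h(r(t))\,e^{im(\theta(t)-\varpi t)}=\sum_{n\in\mathbb Z}h_{n,m}(E,L)\,e^{in\Omega t}.
\]
With $\omega_{n,m}:=n\Omega+m\varpi$ and a constant phase $\alpha_0$, this gives
\[
\phi(\Gamma_\alpha Z_tz)=\sum_{n,m}a_m\,h_{n,m}\,e^{i\omega_{n,m}t}e^{im(\alpha+\alpha_0)} .
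\]
On each term $(\lambda+\cD)^{-1}\cR$ acts as multiplication by $im/(\lambda+i\omega_{n,m})$. The average in \eqref{form1} is real, so Parseval's identity yields
\begin{equation}\label{form2}
\big\langle\phi\,(\lambda+\cD)^{-1}\cR\phi\big\rangle=\sum_{n,m}a_m^2\,|h_{n,m}|^2\,\frac{m\,\omega_{n,m}}{\lambda^2+\omega_{n,m}^2}.
\end{equation}
For $n\ne0$ we have $|\omega_{n,m}|\ge(2\pi-\ell\vartheta)/T\ge c$, by \eqref{nonres} and Lemma \ref{lem:prec}. These terms sum to at most $C\|h\|_\infty^2$ in absolute value, uniformly in $\lambda$. The terms with $n=0$ are nonnegative because $\varpi>0$, and we keep only the one with $m=\ell$. Since $F_L\in L^1(dz)$,
\begin{equation}\label{form3}
\begin{gathered}
\langle\cM_\lambda\phi,\phi\rangle_\X\le\|\phi\|_\X^2+C\|h\|_\infty^2-I_\lambda(h),\\
I_\lambda(h):=\int_{\cO(r_0)}|F_L|\,a_\ell^2\,|h_{0,\ell}|^2\,\frac{\ell^2\varpi}{\lambda^2+\ell^2\varpi^2}\,dz ,
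\end{gathered}
\end{equation}
with $C$ independent of $\lambda$. As $\lambda\downarrow0$, $I_\lambda(h)$ increases to a limit $I_0(h)\in[0,\infty]$. By monotone convergence, \eqref{measure} and the bound $LT/\varpi\ge c$ from Lemma \ref{lem:prec},
\begin{equation}\label{I0}
I_0(h)\ge c\iint|F_L(E,L)|\,|h_{0,\ell}(E,L)|^2\,dL\,dE ,
\end{equation}
where the integral extends over the values of $(E,L)$ taken on $\cO(r_0)$.

\textbf{Step 2. Choice of the test space.} Choose $r_0<r_1<\dots<r_N\le R$ so that each set $\Sigma_j:=\Sigma\cap(U(r_{j-1}),U(r_j))$ has positive measure. Let $h_j\ge0$ be smooth and positive exactly on $(r_{j-1},r_j)$. We claim that $I_0(h)=\infty$ for every nonzero $h=\sum c_jh_j$.

Let $j$ be the smallest index with $c_j\ne0$, and fix $E\in\Sigma_j$. As $L\to0$ we have $r_-\to0$ and $r_+\uparrow U^{-1}(E)\in(r_{j-1},r_j)$. For small $L$ the orbit thus lies in $\cO(r_0)$, and $h=c_jh_j$ along it. The times $t\in[0,T]$ with $r(t)\ge r_0$ form an interval centred at $T/2$. On this interval $|\dot\theta-\varpi|\le CL$, and at its centre $\theta-\varpi t=\pi/2$. Hence
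\[
h_{0,\ell}(E,L)=\frac{(-1)^{\ell/2}c_j}{T}\int_0^Th_j(r(t))\,dt+O(L).
\]
Since $|\dot r|$ is bounded, the integral is at least $c\int_{r_-}^{r_+}h_j\,dr$, which has a positive limit. So $\liminf_{L\to0}|h_{0,\ell}(E,L)|>0$. On the other hand, for $E\in\Sigma$ and every $L_1>0$,
\[
\int_0^{L_1}|F_L|\,dL=F(E,0^+)-F(E,L_1)=\infty .
\]
The inner integral in \eqref{I0} is therefore infinite for all $E\in\Sigma_j$, which proves the claim.

\textbf{Step 3. Conclusion.} On the unit sphere of $\operatorname{span}\{h_1,\dots,h_N\}$, consider the set where the upper bound in \eqref{form3} is negative. It is open, and it grows as $\lambda$ decreases. By Step 2 these sets cover the sphere. By compactness one of them is the whole sphere.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lin}}
For $\ell=2$, choose $r_0$ so small that $\Sigma\cap(U(r_0),E_0)$ has positive measure. Condition \eqref{nonres} holds because $\vartheta\le\pi-c$. For general even $\ell$, under the second hypothesis of the theorem, choose $r_0$ close to $R$ and use the last claim of Lemma \ref{lem:prec}. In both cases Proposition \ref{prop:neg} and Theorem \ref{thm:crit} give arbitrarily many independent growing modes of degree $\ell$. For each $\gamma>0$, only finitely many independent ones have eigenvalue at least $\gamma$. Their eigenvalues therefore accumulate at $0$. \qed

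\subsection{Nonlinear instability}
Let $f$ be a classical solution of \eqref{VP} with nonnegative datum in $C^1_c$, and let $g:=f-f_0$. Let $V_{t,\tau}$ be the isometry of $L^1$ that transports functions from time $\tau$ to time $t$ along the characteristics of $f$. The invariance of $f_0$ under $Z_t$ gives $\cD f_0=0$ in distributions on $\RR^6$. So $g\in C([0,\infty);L^1)$ is a weak solution of
\[
\partial_tg+v\cdot\nabla_xg-\nabla\phi_f\cdot\nabla_vg=\cK g .
\]
The vector field here is divergence free and Lipschitz in $z$, locally uniformly in time. Hence
\begin{equation}\label{duhamel}
g(t)=V_{t,0}\,g(0)+\int_0^tV_{t,\tau}\,\cK g(\tau)\,d\tau,\qquad\text{and so}\qquad\|g(t)\|\le e^{\|\cK\|t}\|g(0)\| .
\end{equation}

\begin{lemma}\label{lem:flow}
Let $\mathscr C\subset L^1$ be compact and let $\gamma,\sigma>0$. There is $\eps>0$ such that, for every solution as above with $\|g\|\le\eps$ on an interval $[0,t_*]$,
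\[
\|(V_{t,\tau}-S_{t-\tau})k\|\le\sigma e^{\gamma(t-\tau)/2}\qquad\text{for all }k\in\mathscr C,\quad0\le\tau\le t\le t_* .
\]
\end{lemma}

\begin{proof}
Both operators are isometries. So the bound holds when $t-\tau$ exceeds some $t_1=t_1(\mathscr C,\gamma,\sigma)$. For $t-\tau\le t_1$, cover $\mathscr C$ by finitely many balls of radius $\sigma/4$ with centres in $C^1_c(\mathscr U)$. It suffices to bound the left side by $\sigma/2$ for each centre $k$. The functions $S_{t'}k$, $0\le t'\le t_1$, are bounded in $C^1$ and supported in a fixed compact set, and
\[
(V_{t,\tau}-S_{t-\tau})k=\int_\tau^tV_{t,t'}\big(\nabla\phi_{g(t')}\cdot\nabla_vS_{t'-\tau}k\big)\,dt' .
\]
Since $\|\nabla\phi_g\|_{L^1(B)}\le C_B\|g\|$ for every ball $B\subset\RR^3$, this has norm at most $C_kt_1\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonlin}]
Let $g_*$ be the growing mode, with $\|g_*\|=1$ and eigenvalue $\lambda_*$. Since $g_*=\cG_{\lambda_*}\phi_{g_*}$, it is even and vanishes outside $\{E<E_0\}$. Fix $\gamma\in(0,\lambda_*)$ for which \eqref{dich} holds. Below, $c$ and $C$ do not depend on $\sigma$, $\eps$ or $\delta$.

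Let $\sigma\le\frac14$ be small. Choose a real even $g_\sharp\in C_c^\infty(\{E<E_0,L>0\})$ with $\|g_\sharp-g_*\|\le\sigma$. The data in the theorem then satisfy $\|g(0)-\delta g_*\|\le2\sigma\delta$. Let $\mathscr C$ consist of $g_*$ and of the closure of the image of the unit ball under $\cK$. Take $\eps$ from Lemma \ref{lem:flow}, with $\eps\le M/2$, where $M:=\|f_0\|$. Finally let $\delta_0\le\frac12$ be so small that $2\delta_0e^{\|\cK\|}<\eps$.

\textbf{Step 1. The solution follows the unstable subspace.} Suppose that $\|g\|\le\eps$ on $[0,t_*]$, and write $\|g\|_\gamma:=\sup_{0\le t\le t_*}e^{-\gamma t}\|g(t)\|$. Note that $\|g\|_\gamma\ge\delta/2$. Define
\[
\mathsf e(t):=(V_{t,0}-S_t)g(0)+\int_0^t(V_{t,\tau}-S_{t-\tau})\cK g(\tau)\,d\tau .
\]
By Lemma \ref{lem:flow},
\[
\|\mathsf e\|_\gamma\le5\sigma\delta+2\sigma\gamma^{-1}\|g\|_\gamma\le C\sigma\|g\|_\gamma .
\]
By \eqref{duhamel}, $w:=g-\mathsf e$ satisfies $w(t)=S_tg(0)+\int_0^tS_{t-\tau}\cK(w+\mathsf e)\,d\tau$. It is thus the mild solution of $\partial_tw=\cL w+\cK\mathsf e$ with $w(0)=g(0)$. Setting $u:=\Pi_uw(t_*)$, we can write
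\[
w(t)=e^{(t-t_*)\cL}u+e^{t\cL}\Pi_sg(0)+\int_0^te^{(t-\tau)\cL}\Pi_s\cK\mathsf e\,d\tau-\int_t^{t_*}e^{(t-\tau)\cL}\Pi_u\cK\mathsf e\,d\tau .
\]
Since $\Pi_sg_*=0$, we have $\|\Pi_sg(0)\|\le C\sigma\delta$. Then \eqref{dich} gives
\[
\|g-e^{(\cdot-t_*)\cL}u\|_\gamma\le C\sigma\|g\|_\gamma,\qquad\|e^{(\cdot-t_*)\cL}u\|_\gamma\le Ce^{-\gamma t_*}\|u\| .
\]
For small $\sigma$ we conclude that
\begin{equation}\label{shadow}
\delta/2\le\|g\|_\gamma\le Ce^{-\gamma t_*}\|u\|,\qquad\|g(t)-e^{(t-t_*)\cL}u\|\le C\sigma\|u\|\quad\text{on }[0,t_*].
\end{equation}
In particular $\frac12\|u\|\le\|g(t_*)\|\le2\|u\|$, and so $t_*\le\gamma^{-1}\log(C\eps/\delta)$. There is therefore a first time at which $\|g\|=\eps$, and from now on $t_*$ denotes that time. It satisfies $1\le t_*\le C_0|\log\delta|$, the lower bound coming from \eqref{duhamel}. Moreover $\|u\|\ge\eps/2$.

\textbf{Step 2. The density is not radial.} Let $\mathscr T$ be the set of $\psi\in C^1_c(\RR^3\setminus\{0\})$ with $|\psi|,|\nabla\psi|\le1$ and with mean zero on each sphere centred at $0$. An integrable function is radial if and only if it is orthogonal to $\mathscr T$. On the finite-dimensional space $\Ran\Pi_u$ consider the seminorm
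\[
[k]:=\sup_{-1\le t\le0}\ \sup_{\psi\in\mathscr T}\Big|\int\psi(x)\,e^{t\cL}k\,dz\Big| .
\]
Differentiation in $t$ shows that its null space is invariant under $\cL$. If that space were nontrivial, it would contain an unstable eigenfunction with radial density, contrary to Proposition \ref{prop:radial}. So $[k]\ge c\|k\|$. We now fix $\sigma$ small compared with this constant. By \eqref{shadow}, and since $\rho_0$ is radial, there are $t\in[t_*-1,t_*]$ and $\psi\in\mathscr T$ such that $\rho:=\rho_{f(t)}$ satisfies
\begin{equation}\label{moment}
\Big|\int\psi\rho\,dx\Big|\ge c\,\eps .
\end{equation}

\textbf{Step 3. Other centres.} Let $\tilde\rho$ be radial and $\eta:=\|\rho-\tilde\rho(\cdot-a)\|_{L^1}$. We may assume $\eta\le M/4$. By uniqueness $f(t)$ is even, hence so is $\rho$. Also $\rho$ is within $2\eta$ of its reflection through $a$. Therefore $\|\rho-\rho(\cdot+2na)\|_{L^1}\le2n\eta$ for all $n\ge1$.

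If $a\ne0$, take $n=\lceil R/|a|\rceil$. Then $\rho_0$ and $\rho_0(\cdot+2na)$ do not overlap. As $\|\rho-\rho_0\|_{L^1}\le\eps\le M/2$, we get $M\le2n\eta\le2\eta(1+R/|a|)$. Thus $|a|\le4R\eta/M$. Since $\int\psi\tilde\rho=0$,
\[
\Big|\int\psi\rho\Big|\le\Big|\int\psi(\cdot-a)\,\rho\Big|+|a|\,\|\rho\|_{L^1}\le C\eta .
\]
Together with \eqref{moment}, this proves \eqref{break}.
\end{proof}

\section{Extension to smooth and almost isotropic galaxies}

A negative direction of $\cM_\lambda$ at a fixed $\lambda>0$ survives small changes of the steady state. We use this to remove the singularity at $L=0$.

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
\textbf{Step 1. A family of steady states.} Let $R_*$ be the radius of $f_*$, and let $W_0>0$ be its value of $E_0-U(0)$. Put $\beta_0:=\min\{\frac14,\frac1{2p}\}$. For $(\beta,b)\in[0,\beta_0]\times[0,1]$ define
\[
\varrho_{\beta,b}(r,W):=\int G\big(W-\tfrac12|v|^2\big)\big(b^2+r^2|v_\perp|^2\big)^{-\beta}dv .
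\]
We have $(b^2+L^2)^{-\beta}\le1+L^{-2\beta_0}$. So $\varrho_{\beta,b}(r,W)$ is jointly continuous in its four arguments for $r>0$. By \eqref{Gprime}, for $r\le R_*+1$ and $W\le W_0$, both $\varrho_{\beta,b}$ and its Lipschitz constant in $W$ are at most $Cr^{-1/2}$. The Volterra equation
\begin{equation}\label{volterra}
W(r)=W_0-4\pi\int_0^r\tau\Big(1-\frac\tau r\Big)\varrho_{\beta,b}(\tau,W(\tau))\,d\tau
\end{equation}
therefore has a unique continuous solution on $[0,R_*+1]$. It is decreasing and solves $\Delta W=-4\pi\varrho_{\beta,b}(r,W)$. By Gronwall's inequality it depends continuously on $(\beta,b)$ in the uniform norm.

For $\beta=0$ the solution is the function $E_0-U$ associated with $f_*$, which is negative at $R_*+1$. After decreasing $\beta_0$, every solution thus has a zero $R<R_*+1$. Beyond this zero $W=M/r-M/R$ for some $M>0$, and we extend $W$ by this formula. Set $E_0:=-M/R$ and $U:=E_0-W$. Then
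\[
f_{\beta,b}:=G\big(W-\tfrac12|v|^2\big)(b^2+L^2)^{-\beta}
\]
is a steady state, admissible by Lemma \ref{lem:examples}. These states are supported in a common ball and are bounded there by $C(1+L^{-1/p})$. Since $1/L$ is locally integrable, $(\beta,b)\mapsto f_{\beta,b}$ is continuous into $L^p$ by dominated convergence. Also $f_{0,b}=f_*$. We fix $\beta>0$ with $\|f_{\beta,0}-f_*\|_{L^p}<\eta$. Then 1) holds for $f_{\beta,b}$ when $b$ is small.

Let $b>0$ and $G\in C^k(\RR)$. Since $L^2$ is a polynomial, $\varrho_{\beta,b}$ is a $C^k$ function of $(x,W)$. Elliptic regularity, starting from $U\in C^1$, gives $U\in C^{k+1}$. This proves 2).

\textbf{Step 2. Persistence of the negative directions.} For $f_{\beta,0}$ we have $\Sigma=(U(0),E_0)$. By Lemma \ref{lem:prec} and Proposition \ref{prop:neg}, its operator $\cM_\lambda$ is negative definite on an $N$-dimensional space $V\subset\X_2\cap C_c^\infty$, for some $\lambda>0$. Let $\cM^b_\lambda$ and $Z^b_t$ be the operator and the flow associated with $f_{\beta,b}$. For $\phi,\psi\in V$,
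\begin{equation}\label{Mb}
\langle\cM^b_\lambda\phi,\psi\rangle_\X=\langle\phi,\psi\rangle_\X+\int_0^\infty e^{-\lambda t}\int(\nabla\phi\cdot\nabla_vf_{\beta,b})\;\psi\circ Z^b_t\,dz\,dt .
\end{equation}

Let $b\to0$. The force fields converge locally uniformly away from the origin, where their limit is $C^1$. So $Z^b_tz\to Z^0_tz$ for all $z\in\mathscr U$ and all $t$. Next, $\nabla_vf_{\beta,b}\to\nabla_vf_{\beta,0}$ almost everywhere, and we check convergence in $L^1$. The term containing $F_L$ is dominated by $C|x|L^{-1-2\beta}$, which is locally integrable. For the term containing $F_E$, fix $e_1>0$. Where $W-\frac12|v|^2\ge e_1$ it is dominated by $C_{e_1}L^{-2\beta}$. On the remaining set its integral is at most $CG(e_1)$, uniformly in $b$, by the computation \eqref{Gprime}. As $G(e_1)\to0$ when $e_1\to0$, convergence in $L^1$ follows.

Hence \eqref{Mb} is continuous at $b=0$, and $\cM^b_\lambda$ is negative definite on $V$ for small $b>0$. Theorem \ref{thm:crit} now gives 3).
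\end{proof}

\begin{remark}[Infinitely smooth examples]\label{rem:Cinfty}
For $a>0$ let $G_a(\zeta):=\zeta\exp(-a/\zeta)$ for $\zeta>0$, and $G_a(\zeta):=0$ otherwise. Then $G_a\in C^\infty(\RR)$, $0<G_a'\le1$ on $(0,\infty)$, and $G_a(\zeta)\to\zeta_+$ uniformly as $a\to0$. The isotropic polytrope with $k=1$ has finite radius. By the continuity argument for \eqref{volterra}, so does the isotropic state with profile $G_a$ and the same $W_0$, for small $a$. Theorem \ref{thm:smooth} applied to this state yields nonlinearly unstable spherical steady states in $C_c^\infty(\RR^6)$ with $F_E<0$ wherever $F>0$.
\end{remark}

\end{document}
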